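\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\He}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\ph}{\varphi}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\bk}{\mathbf k}
\newcommand{\one}{\mathbf 1}

\title{Cutoff and uniform spectral gap for the kinetic Brownian motion in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the kinetic Brownian motion with small noise $\sigma$ on a closed manifold of dimension $d$ with Anosov geodesic flow, for instance a manifold of negative curvature. We prove that its semigroup converges to equilibrium at an exponential rate independent of $\sigma$, after a delay of order $\ln(1/\sigma)$. In particular the spectral gap does not close as $\sigma\to0$. On every such surface, the process started at a typical point has a total variation cutoff at time $4h^{-1}\ln(1/\sigma)$, where $h$ is the entropy of the Liouville measure. In dimension $d$ we obtain a cutoff at time $2dh^{-1}\ln(1/\sigma)$ under a condition on the Lyapunov exponents, satisfied by real and complex hyperbolic manifolds and by quarter-pinched $3$-manifolds. We also prove gradient estimates, and exponential decay of correlations uniformly in $\sigma$. The main tool is a comparison of Malliavin matrices which allows one to amplify the noise in the middle of a trajectory.
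\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The context of the problem}

The kinetic Brownian motion on a Riemannian manifold $M$ is a random curve of unit speed whose direction diffuses on the unit sphere. Position and direction together form a hypoelliptic diffusion on the unit tangent bundle $SM$, with generator
\[
L_\sigma=X+\frac{\sigma^2}{2}\Delta_V .
\]
Here $X$ generates the geodesic flow and $\Delta_V$ is the Laplacian of the fibres. The process tends to the geodesic flow as $\sigma\to0$ and, after a change of time, to Brownian motion as $\sigma\to\infty$; see Li \cite{Li} and Angst, Bailleul and Tardif \cite{ABT}. We ask how fast it forgets its starting point.

Our point of departure is the work of Arnaudon, B\'en\'efice, Bonnefont and F\'eral \cite{ABBF}. In the plane, they control the reduced Malliavin matrix in large time and deduce polynomially decaying gradient estimates. We refer to Bouin and Frouvelle \cite{BF} for other estimates in flat geometry. In the plane, $\sigma$ can be removed by scaling. On a curved manifold it cannot, and the problem is to understand the joint effect of the noise and of the geometry.

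On a closed manifold, exponential convergence for fixed $\sigma$ is proved by Baudoin and Tardif \cite{BT}. The regime $\sigma\to\infty$ is described by Kolb, Weich and Wolf \cite{KWW} and by Ren and Tao \cite{RT}: the spectral gap is then governed by that of the Laplacian of $M$. The regime $\sigma\to0$ depends on the dynamics. On a flat torus the gap is at most $(d-1)\sigma^2/2$, as functions of the direction show. In negative curvature the geodesic flow mixes exponentially, by Dolgopyat \cite{Do} and Liverani \cite{Liv}, so one expects the gap to stay open. Drouot \cite{Dr} proved that the eigenvalues of $L_\sigma$ converge to the Pollicott--Ruelle resonances of the flow on compact subsets of $\mathbb C$. This does not prevent eigenvalues with large imaginary part from approaching the imaginary axis.

More is known when $\Delta_V$ is replaced by an elliptic operator on $SM$. Exponential mixing then gives a dissipation time $O(\ln^2(1/\sigma))$ by general arguments \cite{FI,CDE}. A uniform gap was proved by Dyatlov and Zworski \cite{DZ}, and the corresponding semigroup bound by Tao and Zworski \cite{TZ}, using the resolvent estimates of Nonnenmacher and Zworski \cite{NZ}. The kinetic noise is much weaker. It reaches the direction of $X$ only through the third order bracket already met in \cite{ABBF}, and regularises this direction at scale $\sigma^2$ instead of $\sigma$.

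We prove the uniform gap for the kinetic Brownian motion in every dimension. We also determine the asymptotic mixing time on every surface with Anosov geodesic flow, and on a class of manifolds of higher dimension. To our knowledge both results are new. Cutoff at a time given by an entropy is known for several sequences of growing graphs or surfaces \cite{LP,BLPS,GK,EV}, and the $L^2$ dissipation time of noisy toral automorphisms was computed in \cite{FW}. These works rely on randomness of the space, on an optimal spectral bound or on an algebraic structure. Here the manifold is fixed and its curvature may vary.

Some ingredients come from elsewhere. The gain of a square root of the unstable Jacobian in Section \ref{S4} is the mechanism behind the spectral bounds of Tsujii \cite{Ts} and of \cite{NZ}. Discarding atypical trajectories before an $L^2$ estimate is a standard device for cutoff, see \cite{BLPS}. The lower bound on the mixing time is a covering argument of the kind used for the Margulis--Ruelle inequality.

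\subsection{Organisation and main results}

Let $P^\sigma_t$ be the semigroup, $\mu$ the Liouville probability measure and $\Pi g=\int g\,d\mu$.

Section \ref{S2} introduces the model, with a noise intensity which may depend on time. For times up to a small multiple of $\ln(1/\sigma)$, the process is approximated by the lift of a Gaussian martingale to the Heisenberg group (Proposition \ref{Plin}).

Section \ref{S3} contains the main idea. By hyperbolicity, the Malliavin matrix of this martingale is dominated by the contributions of the two ends of the time interval. Hence, after averaging along the flow over a time $\tau$, the noise in the middle can be increased almost without changing the transition kernel (Proposition \ref{Praise}). By repetition, it can be raised from $\sigma$ to nearly $\sqrt\tau$.

In Section \ref{S4} we show that, at this level of noise, functions oscillating along the flow at frequency $1/\tau$ or more are contracted in $L^2$ by the inverse square root of the unstable Jacobian (Proposition \ref{Posc}).

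The main results are in Section \ref{S5}. Let $h$ be the entropy of the geodesic flow for $\mu$, and $\chi$ its smallest positive Lyapunov exponent. Theorem \ref{T1} states that, as $\sigma\to0$, in $\mu$-probability with respect to the starting point $z$,
\[
d_{\TV}\big(P^\sigma_{c\ln(1/\sigma)}(z,\cdot),\mu\big)\longrightarrow
\begin{cases}
1&\text{if } c<2d/h,\\
0&\text{if } c>\max(2d/h,\,2/\chi).
\end{cases}
\]
On a surface $h=\chi$, so both thresholds equal $4/h$. The theorem has a version which is uniform in $z$, and Corollary \ref{Ccut} lists cases in which the thresholds agree.

In every dimension, with no condition on the exponents, Theorem \ref{T2} provides $\gamma,K>0$ such that for all small $\sigma$, all $t\ge0$ and all $p\in[1,\infty]$,
\[
\|P^\sigma_t-\Pi\|_{L^p\to L^p}\le2\sigma^{-K}e^{-\gamma t}.
\]
The uniform spectral gap and a gradient estimate follow. Finally, Theorem \ref{T3} removes the factor $\sigma^{-K}$ for smooth observables:
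\[
\Big|\int f\,(P_t^\sigma-\Pi)g\,d\mu\Big|\le Ce^{-\gamma't}\|f\|_{C^1}\|g\|_{C^1}.
\]

\section{Presentation of the model and linearisation}\label{S2}

\subsection{The model on $SM$ and its time-dependent version}

Throughout, $M$ is a smooth closed connected Riemannian manifold of dimension $d\ge2$ whose geodesic flow $\ph_t$ is Anosov. We put $n=d-1$ and equip $SM$ with the Sasaki metric. From now on $C$ and $c$ denote positive constants which depend only on $M$ and may change from line to line. Standard facts on geodesic and Anosov flows can be found in \cite{Pa,FH}.

Let $\alpha$ be the contact form of $SM$, let $\cH=\ker\alpha$, and let $\Omega$ be the symplectic form $-d\alpha$ on $\cH$. The flow preserves all three, and $X$ is the Reeb field of $\alpha$. Embed $M$ isometrically in a Euclidean space, and let $V_i$ be the gradient, along the fibres, of the $i$-th coordinate of the velocity. Then $\Delta_V=\sum_iV_i^2$. The fields $V_i$ and $[X,V_i]$ lie in $\cH$ and span it at every point.

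A \emph{profile} of length $t$ is a piecewise constant function $\vs:[0,t]\to[0,1]$. With independent Brownian motions $B^i$, consider
\begin{equation}\label{Esde}
dZ_u=X(Z_u)\,du+\vs(u)\sum_iV_i(Z_u)\circ dB^i_u,
\qquad P[\vs]g(z)=\E_z[g(Z_t)].
\end{equation}
The constant profile $r$ gives $P^r_t$. The zero profile gives $U_tg=g\circ\ph_t$. A product of such kernels is the kernel of the concatenated profile, read from left to right. Gronwall's lemma, applied to \eqref{Esde} and to its derivative flow, gives
\begin{equation}\label{Egron}
\|P[\vs]g\|_{C^1}\le Ce^{Ct}\|g\|_{C^1},\qquad
\|P[\vs]g-U_tg\|_\infty\le Ce^{Ct}\|\vs\|_\infty\|g\|_{C^1}.
\end{equation}

All these kernels preserve $\mu$. The adjoint of $P[\vs]$ is conjugate, by the flip $(x,v)\mapsto(x,-v)$, to the kernel of the reversed profile. Hence our $L^p$ and $C^1$ estimates on these kernels also hold for their adjoints.

For a signed measure $\nu$ we write $\|\nu\|$ for the mass of $|\nu|$. For a signed kernel $K$ we put
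\[
\|K\|_{\sup}=\sup_z\|K(z,\cdot)\|,\qquad \|K\|_{\rm av}=\int\|K(z,\cdot)\|\,d\mu(z).
\]

\subsection{The tangent flow}

The Anosov property gives a continuous invariant splitting $\cH=E^+\oplus E^-$ into Lagrangian subspaces, with
\[
\|D\ph_{-t}|_{E^+}\|+\|D\ph_t|_{E^-}\|\le Ce^{-ct},\qquad t\ge0 .
\]
Define
\[
J_t(z)=\big|\det D\ph_t|_{E^+(z)}\big|,\qquad
\ell_t(z)=\min\{|D\ph_te|:\ e\in E^+(z),\ |e|=1\}.
\]
Since $\Omega$ is an invariant nondegenerate pairing of $E^+$ with $E^-$,
\begin{equation}\label{Edual}
\big|\det D\ph_t|_{E^-(z)}\big|\le C/J_t(z),\qquad \|D\ph_t|_{E^-(z)}\|\le C/\ell_t(z).
\end{equation}
We shall use Liverani's theorem on contact Anosov flows \cite{Liv}: there is $\gamma_0>0$ such that
\begin{equation}\label{Eliv}
\Big|\int f\,(U_t-\Pi)g\,d\mu\Big|\le Ce^{-\gamma_0t}\|f\|_{C^1}\|g\|_{C^1},\qquad t\ge0.
\end{equation}
In particular $\mu$ is ergodic. By the theorems of Birkhoff and Kingman, the limits
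\[
h=\lim_{t\to\infty}t^{-1}\ln J_t(z),\qquad \chi=\lim_{t\to\infty}t^{-1}\ln\ell_t(z)
\]
exist and are constant almost everywhere. They are the sum and the smallest of the positive Lyapunov exponents, and $h$ is the entropy of $\mu$ by Pesin's formula. By subadditivity we can also define the positive numbers
\[
h_-=\lim_{t\to\infty}\frac{\ln\min J_t}t,\qquad
h_+=\lim_{t\to\infty}\frac{\ln\max J_t}t,\qquad
\chi_-=\lim_{t\to\infty}\frac{\ln\min \ell_t}t .
\]

For a covector $\xi\in\cH_z^*$, let $\xi_u=\xi\circ(D\ph_u)^{-1}\in\cH^*_{\ph_uz}$.

\begin{lemma}\label{Lcov}
For every $u$,
\begin{equation}\label{Eobs}
\int_u^{u+1}\sum_i\xi_v(V_i)^2\,dv\ge c|\xi_u|^2 .
\end{equation}
If $T\ge1$ and $T\le u\le2T+1$, then
\begin{equation}\label{Econv}
|\xi_u|\le C\Big(\frac{|\xi_0|}{\ell_T(z)}+\frac{|\xi_{3T}|}{\ell_T(\ph_{2T}z)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The derivative of $v\mapsto\xi_v(V_i)$ is $\xi_v([X,V_i])$. So the integral in \eqref{Eobs} vanishes only if $\xi_u=0$, and \eqref{Eobs} follows by compactness.

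The norm $|\xi_u|$ changes by a bounded factor in unit time, so for \eqref{Econv} we may assume $u\le2T$. For a unit vector $e\in E^+(\ph_uz)$ we have $\xi_u(e)=\xi_0(D\ph_{-u}e)$ and $|D\ph_{-u}e|\le C/\ell_T(z)$. For a unit vector $e\in E^-(\ph_uz)$ we have $\xi_u(e)=\xi_{3T}(D\ph_{3T-u}e)$, and $|D\ph_{3T-u}e|\le C/\ell_T(\ph_{2T}z)$ by \eqref{Edual}. The angle between $E^+$ and $E^-$ is bounded below, which gives the claim.
\end{proof}

\subsection{Heisenberg charts and regularisation in time one}

Let $\He_z=\cH_z\times\R$ be the Heisenberg group, with product, gauge and dilations
\[
(w,s)(w',s')=\big(w+w',\,s+s'+\tfrac12\Omega(w,w')\big),
\]
\[
|(w,s)|=|w|+|s|^{1/2},\qquad \delta_r(w,s)=(rw,r^2s).
\]
We identify $e\in\cH_z$ with $(e,0)$. Then $E^+(z)$ and $E^-(z)$ are abelian subgroups, and $|yy'|\le C(|y|+|y'|)$. The left invariant fields $W_e=(e,\frac12\Omega(w,e))$ span the kernel of $\alpha_0=ds-\frac12\Omega(w,dw)$.

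Compose the charts of a finite Darboux atlas with left translations and linear symplectic maps. This gives, for every $z$, a chart $\psi_z$ from a ball of fixed radius in $\He_z$ into $SM$ such that
\[
\psi_z(0)=z,\qquad\psi_z^*\alpha=\alpha_0,\qquad D\psi_z(0)|_{\cH_z}={\rm id}.
\]
The derivatives of $\psi_z$ and $\psi_z^{-1}$ are bounded uniformly in $z$. In these charts $\mu$ is a fixed multiple of Lebesgue measure, and $\ph_s$ is the translation by $(0,s)$.

Let $\rho$ be the Carnot--Carath\'eodory distance of $\cH$. All balls $B(z,r)$ in $SM$ refer to $\rho$. For small $y,y'$ and $r$, uniformly in $z$,
\[
\rho(\psi_zy,\psi_zy')\asymp|y^{-1}y'|,\qquad\mu(B(z,r))\asymp r^{2d}.
\]
Since $\ph_t$ preserves $\cH$, it is $Ce^{C|t|}$-Lipschitz for $\rho$. For the same reason, the pull-back of $V_i$ by $\ph_u\circ\psi_z$ has the form $y\mapsto W_{b_i(u,y)}(y)$ with $b_i(u,y)\in\cH_z$. The derivatives of $b_i$ up to order $k$ are bounded by $C_ke^{C_k|u|}$, and
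\begin{equation}\label{Eb}
b_i(u):=b_i(u,0)=(D\ph_u)^{-1}V_i(\ph_uz).
\end{equation}

We use H\"ormander's interior estimate in its usual uniform form \cite{Ho,Ko}. Consider systems of vector fields $(Y_0,Y_1,\dots,Y_k)$ on a bounded open set $O$ of a Euclidean space. Suppose that they are uniformly bounded in every $C^j(O)$, and that their brackets up to a fixed length span with a determinant bounded below. Then for $O'\Subset O$, smooth solutions of $(Y_0+\frac12\sum_{i\ge1}Y_i^2)F=0$ have $\|F\|_{C^1(O')}$ bounded by a fixed multiple of $\|F\|_{L^2(O)}$. We apply this after a rescaling in the manner of \cite{NSW}.

\begin{lemma}\label{Lreg}
For $r$ small enough and $g$ bounded measurable,
\[
|P^r_1g|+r|\nabla_{\cH}P_1^rg|+r^2|XP_1^rg|\le C\min\big(\|g\|_\infty,\ r^{-d}\|g\|_2\big).
\]
In particular $P_1^rg$ is $C\|g\|_\infty/r$-Lipschitz for $\rho$.
\end{lemma}

\begin{proof}
By approximation we may take $g$ smooth. On $\{|u|<\frac12,\ |y|<1\}$, the function $F(u,y)=(P^r_{1-u}g)(\ph_u\psi_z\delta_ry)$ solves
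\[
\partial_uF+\frac12\sum_iY_i^2F=0,\qquad Y_i=W_{b_i(u,\delta_ry)} .
\]
The coefficients are smooth uniformly in $z$ and $r$. We have $[\partial_u,Y_i]=W_{\partial_ub_i}$, and $\partial_ub_i$ represents the pull-back of $[X,V_i]$. So the vectors $b_i$ and $\partial_ub_i$ span $\cH_z$ uniformly. Since $\alpha_0([W_b,W_{b'}])=\Omega(b,b')$, also for variable $b$ and $b'$, one more bracket gives the last direction uniformly. Hence $|F|+|\nabla F|\le C\|F\|_{L^2}$ at the origin. Finally $\|F\|_{L^2}\le C\min(\|g\|_\infty,r^{-d}\|g\|_2)$, because the semigroup contracts both norms and $\delta_r$ has Jacobian $r^{2d}$.
\end{proof}

\subsection{The linearised process and its Malliavin matrix}

Given $z$ and a profile $\vs$ of length $t$, define $\zeta_u=(w_u,s_u)\in\He_z$ by
\[
w_u=\sum_i\int_0^u\vs(v)b_i(v)\,dB_v^i,\qquad s_u=\frac12\int_0^u\Omega(w_v,dw_v).
\]
If $\vs\le r$, Doob's inequality gives
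\begin{equation}\label{Ezeta}
\E\sup_{u\le t}|\zeta_u|^2\le Cte^{Ct}r^2 .
\end{equation}
The variable $w_t$ is a centred Gaussian. Its covariance, which is the reduced Malliavin matrix of the linearised equation, is the quadratic form
\begin{equation}\label{Emal}
\Sigma_z[\vs](\xi)=\int_0^t\vs(u)^2\sum_i\xi_u(V_i)^2\,du,\qquad\xi\in\cH_z^* .
\end{equation}

\begin{proposition}\label{Plin}
There are $\theta\in(0,10^{-3})$ and $\bar r>0$ with the following property. Call $(r,t)$ \emph{admissible} if $0<r\le\bar r$ and $0\le t\le\theta\ln(1/r)$, and put $R=r^{0.99}$. For admissible $(r,t)$ we have $\|D\ph_{-t}\|\le r^{-0.001}$, and the following holds for every $z$.
\begin{enumerate}
\item Let $\vs\le r$ have length $t$, and let $Z_0=\psi_z(y)$ with $|y|\le R$. With probability at least $1-r^\theta$,
\begin{equation}\label{Elin}
|\zeta_t|\le R\qquad\text{and}\qquad\rho\big(Z_t,\ph_t\psi_z(y\zeta_t)\big)\le r^{4/3}.
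\end{equation}
\item If $y\in\He_z$, $e\in\cH_z$ and $|y|,|e|\le r^{0.98}$, then
\begin{equation}\label{Eseg}
\rho\big(\ph_t\psi_z(y),\ph_t\psi_z(ye)\big)\le|D\ph_te|+r^{4/3}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We write $\lesssim$ for an inequality up to a factor $Ce^{Ct}$. We choose $\theta$ and $\bar r$ so that each such factor below is at most $r^{-0.001}$. Let $R'=r^{0.98}$.

Put $Y_u=\psi_z^{-1}\ph_{-u}Z_u=(w'_u,s'_u)$ and $\bar Y_u=y\zeta_u=(\bar w_u,\bar s_u)$. Stop both when one of their gauges reaches $R'$. In It\^o form,
\[
dw'=\vs\sum_ib_i(u,Y)\,dB^i+\beta_u\,du,\qquad ds'=\tfrac12\Omega(w',dw'),\qquad d\bar s=\tfrac12\Omega(\bar w,d\bar w),
\]
with $|\beta_u|\lesssim r^2$. The last two equations have no It\^o correction because $\Omega$ is antisymmetric. As $|b_i(u,Y)-b_i(u)|\lesssim R'$, the $L^2$ norm of $\sup|w'-\bar w|$ is $\lesssim rR'$. From
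\[
2(s'-\bar s)=\int\Omega(w'-\bar w,d\bar w)+\int\Omega\big(w',d(w'-\bar w)\big),
\]
the $L^2$ norm of $\sup|s'-\bar s|$ is $\lesssim rR'^2$. Now
\[
\bar Y^{-1}Y=\big(w'-\bar w,\ s'-\bar s-\tfrac12\Omega(\bar w,w'-\bar w)\big),
\]
so $\E\sup|\bar Y^{-1}Y|\lesssim r^{1/2}R'=r^{1.48}$. By \eqref{Ezeta} and Markov's inequality, with probability at least $1-r^\theta$ we have $\sup|\zeta|\le R$ and $\sup|\bar Y^{-1}Y|\le r^{1.4}$. On this event both gauges stay below $CR<R'$, so no stopping occurs. Applying $\ph_t\psi_z$ gives \eqref{Elin}.

For \eqref{Eseg}, the curve $v\mapsto\ph_t\psi_z(y\cdot(ve))$, $0\le v\le1$, is tangent to $\cH$. Its speed differs from $|D\ph_te|$ by $\lesssim R'|e|\le r^{1.96}$.
\end{proof}

We decrease $\bar r$ whenever convenient. In particular we assume that, for $r\le\bar r$, Lemma \ref{Lreg} applies and $(r,1)$ is admissible. Combining that lemma with \eqref{Ezeta} and with \eqref{Elin} for $y=0$, we get
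\begin{equation}\label{Eshift}
\|(P^r_s-U_s)P_1^r\|_{\sup}\le C(\sqrt s+r^\theta),\qquad 0\le s\le1,\quad r\le\bar r .
\end{equation}

\section{Changing the intensity of the noise}\label{S3}

For $0<\tau\le1$, let $A_\tau=\tau^{-1}\int_0^\tau U_s\,ds$. After this averaging, a kernel depends on its profile essentially through the Malliavin matrix alone.

\begin{lemma}\label{Lcomp}
Let $(r,t)$ be admissible and $r^{5/4}\le r'\le r$. Let $\vs,\vs'\le r$ be profiles of length $t$ such that $0<\Sigma_z[\vs]\le\Sigma_z[\vs']\le(1+\eta)\Sigma_z[\vs]$. Then
\[
\big\|(P[\vs]-P[\vs'])A_\tau P_1^{r'}(z,\cdot)\big\|\le C\big(\eta+r^\theta+e^{Ct}r^2/\tau\big).
\]
\end{lemma}

\begin{proof}
Let $|g|\le1$ and $G=A_\tau P_1^{r'}g$. This function is $C/r'$-Lipschitz for $\rho$, and $|G\circ\ph_s-G|\le2|s|/\tau$. Put $\hat G(w)=G(\ph_t\psi_z(w,0))$ if $|w|\le R$, and $\hat G(w)=0$ otherwise. On the event \eqref{Elin} with $y=0$,
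\[
|G(Z_t)-\hat G(w_t)|\le Cr^{1/12}+2|s_t|/\tau .
\]
By \eqref{Ezeta}, $|P[\vs]G(z)-\E\hat G(w_t)|\le C(r^\theta+e^{Ct}r^2/\tau)$. The same holds for $\vs'$, with the same function $\hat G$. The Gaussian density with covariance $\Sigma_z[\vs']$ is everywhere at least $(1+\eta)^{-n}$ times the one with covariance $\Sigma_z[\vs]$. So the two expectations of $\hat G$ differ by at most $2n\eta$.
\end{proof}

Fix $T\ge3$, $\lambda>0$ and a signed mixture $F$ of the operators $U_s$. We define the \emph{block of level} $k\ge0$ by
\begin{equation}\label{Eblock}
Q_k=P^{r_k}_{T-1}\,F\,P_1^{r_k},\qquad r_k=\sigma e^{k\lambda T}.
\end{equation}
The next result allows us to raise a block by one level when its two neighbours are at least as high.

\begin{proposition}\label{Praise}
Suppose that $F=\big(\int U_s\,\nu(ds)\big)A_\tau$, where $\tau\le\frac18$ and $\nu$ is a signed measure on $[0,\frac18]$ with $\|\nu\|\le2^n$. Let $k',k''\ge k$ and $r=\max(r_{k'},r_{k+1},r_{k''})$. If $(r,3T)$ is admissible and $r_k\ge r^{5/4}$, then for every $z$,
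\[
\big\|Q_{k'}(Q_{k+1}-Q_k)Q_{k''}(z,\cdot)\big\|
\le C\Big(\frac{Te^{2\lambda T}}{\min(\ell_T(z),\ell_T(\ph_{2T}z))^2}+r^\theta+\frac{e^{CT}r^2}\tau\Big).
\]
\end{proposition}

\begin{proof}
Expand the three factors $F$ into shifts $U_s$, keeping only the last $A_\tau$ unexpanded. The kernel becomes a signed mixture, of mass at most $8^n$, of kernels $(P[\vs']-P[\vs])A_\tau P_1^{r_{k''}}$. Here $\vs\le\vs'\le r$ have the same length, which lies in $[3T-1,3T]$. They differ only on a subset of $[T,2T+1]$, where $\vs'=r_{k+1}$. Moreover $\vs\ge r_k$ on $[0,1]$ and on $[3T-2,3T-1]$. By \eqref{Emal} and \eqref{Eobs},
\[
\Sigma_z[\vs](\xi)\ge c\,r_k^2\big(|\xi_0|^2+|\xi_{3T}|^2\big).
\]
By \eqref{Econv},
\[
0\le(\Sigma_z[\vs']-\Sigma_z[\vs])(\xi)\le\frac{CT\,r_{k+1}^2}{\min(\ell_T(z),\ell_T(\ph_{2T}z))^2}\big(|\xi_0|^2+|\xi_{3T}|^2\big).
\]
Lemma \ref{Lcomp} concludes the proof.
\end{proof}

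To iterate this, fix integers $m,S\ge1$ and $\bar k\ge0$. Let $\bk^*$ be the sequence $k_l^*=\min(l-1,m-l,\bar k)$, $1\le l\le m$. Let $\mathcal K$ be the set of integer sequences $\bk=(k_1,\dots,k_m)$ with
\[
0\le k_l\le k_l^*,\qquad|k_{l+1}-k_l|\le S .
\]
A \emph{move} replaces $k_l$ by $k_l+1$ at an index $1<l<m$ such that $k_l\le\min(k_{l-1},k_{l+1})$.

\begin{lemma}\label{Lmove}
Every $\bk\in\mathcal K$ can be transformed into $\bk^*$ by at most $m\bar k$ moves inside $\mathcal K$.
\end{lemma}

\begin{proof}
If $\bk\ne\bk^*$, choose $l$ minimising $k_l$ among the indices with $k_l<k^*_l$. Then $1<l<m$. A neighbour $l'$ of $l$ either is one of these indices, or satisfies $k_{l'}=k^*_{l'}\ge k_l^*-1$. In both cases $k_{l'}\ge k_l$. So raising $k_l$ is a move, and the new sequence is in $\mathcal K$. Each move increases $\sum_lk_l$ by one.
\end{proof}

\section{Contraction of oscillating functions}\label{S4}

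The operator $(I-A_\tau)^n$ suppresses the frequencies much smaller than $1/\tau$ in the direction of the flow. The following estimate will be used with $\tau$ close to $r^2$. Its error term is measured in total variation, so it does not need to be smaller than the $L^2$ bound.

\begin{proposition}\label{Posc}
Let $(r,t)$ be admissible, with $t\ge1$. Let $\vs\le r$ be a profile of length $t$, equal to $r$ on $[0,1]$. Let $\tau\le r^{1.98}$, $0<\eta<1$ and $D=(I-A_\tau)^n$. Let $\mathcal G$ be a Borel set on which $J_t\ge J>0$. Then there is a signed kernel $\hat K$ such that
\begin{equation}\label{EL2}
\|\hat K\|_{\sup}\le2^n,\qquad
\|\hat K\|_{L^2\to L^2}\le C\Big(\frac{\tau}{\eta^2r^2}\Big)^{n/2}J^{-1/2},
\end{equation}
and, for all $z\in\mathcal G$,
\begin{equation}\label{Eapp}
\big\|(P[\vs]DP_1^r-\hat K)(z,\cdot)\big\|\le C(\eta+r^\theta).
\end{equation}
\end{proposition}

\begin{proof}
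We construct the kernel, compare it with $P[\vs]DP_1^r$, and then bound its norm.

\underline{Step 1.} Recall that $R=r^{0.99}$. Take a maximal $cR$-separated family $(z_l)$ in $\mathcal G$, and partition $\mathcal G$ into Borel sets $\mathcal G_l\subset B(z_l,cR)$. We choose $c$ so small that every point of $\mathcal G_l$ can be written $\psi_{z_l}(y)$ with $|ye|\le R$ for all $|e|\le r$.

Fix $l$, and let $\zeta=\zeta_t$ be the linearised process at $z_l$. Let $e^+$ and $e^-$ be independent of each other and of the Brownian motions, and uniformly distributed on
\[
\mathcal E^+=\{e\in E^+(z_l):|e|\le\eta r\},\qquad
\mathcal E^-=\{e\in E^-(z_l):|D\ph_te|\le\eta r\}.
\]
Then $|e^-|\le R$. By \eqref{Edual}, the volumes satisfy
\begin{equation}\label{Evol}
|\mathcal E^+|\,|\mathcal E^-|\ge c(\eta r)^{2n}J .
\end{equation}
Given $g$, put $G=P_1^rg$. Define $G_l$ on $\He_{z_l}$ by $G_l(y)=G(\ph_t\psi_{z_l}y)$ if $|y|\le C_1R$, and $G_l(y)=0$ otherwise. Here $C_1$ is a large constant depending on $M$. We let $D$ act on $\He_{z_l}$ through central translations, and define
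\[
\hat Kg(z)=\E\big[(DG_l)(y\,e^+\zeta\,e^-)\big]\qquad\text{for }z=\psi_{z_l}(y)\in\mathcal G_l .
\]
We set $\hat Kg=0$ outside $\mathcal G$. Clearly $\|\hat K\|_{\sup}\le2^n$.

\underline{Step 2.} Let $|g|\le1$. The kernel $P[\vs]$ begins with $P_1^r$, so $P[\vs]DG$ is $C/r$-Lipschitz by Lemma \ref{Lreg}. Moving the starting point from $\psi_{z_l}(y)$ to $\psi_{z_l}(ye^+)$ therefore costs at most $C\eta$.

The function $DG$ is also $C/r$-Lipschitz. By \eqref{Elin} and \eqref{Eseg}, with probability at least $1-r^\theta$, we have $|\zeta|\le R$ and the process started at $\psi_{z_l}(ye^+)$ ends within distance $\eta r+2r^{4/3}$ of $\ph_t\psi_{z_l}(y')$, where $y'=ye^+\zeta e^-$. On this event $|y'|\le CR$. Since $\tau\le R^2$, we then have $(DG)(\ph_t\psi_{z_l}y')=(DG_l)(y')$ if $C_1$ is large enough. This proves \eqref{Eapp}.

\underline{Step 3.} The sets $\psi_{z_l}(\{|y|\le C_1R\})$ have bounded overlap, and $\ph_t$ preserves $\mu$. Hence $\sum_l\|G_l\|_2^2\le C\|g\|_2^2$. It thus suffices to bound the operator on $L^2(\He_{z_l})$ for each fixed value of $\zeta$.

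Write $\zeta=w^+\,(0,s')\,w^-$ with $w^\pm\in E^\pm$. As $E^\pm$ are abelian subgroups,
\[
e^+\zeta e^-=w^+\,(0,s')\,e^+e^-\,w^- .
\]
Right translations are unitary and commute with $D$. So we only need the norm of $\mathcal TD$, where $\mathcal Tf(y)=\E[f(ye^+e^-)]$.

Use the coordinates $y=x^-x^+(0,s)$ with $x^\pm\in E^\pm$, in which $dx^-dx^+ds$ is a Haar measure. Then
\[
ye^+e^-=(x^-+e^-)\,(x^++e^+)\,\big(0,\ s+\Omega(x^++e^+,e^-)\big).
\]
Take the Fourier transform in $(x^-,s)$, with dual variables $(\xi,\omega)$. For fixed $(\xi,\omega)$, the operator $\mathcal T$ acts on $L^2(E^+)$ with integral kernel
\[
|\mathcal E^+|^{-1}\one_{\mathcal E^+}(x'-x)\,\Psi(x'),\qquad
\Psi(x')=\E\exp\big(i\xi(e^-)+i\omega\Omega(x',e^-)\big).
\]
The map $x'\mapsto\Omega(x',\cdot)$ is an isomorphism from $E^+$ to $(E^-)^*$ with uniformly bounded inverse. By Plancherel's formula, $\|\Psi\|_2^2\le C|\omega|^{-n}|\mathcal E^-|^{-1}$. The Hilbert--Schmidt norm is therefore at most $C(|\omega|^n|\mathcal E^+||\mathcal E^-|)^{-1/2}$. The operator $D$ is a Fourier multiplier of modulus at most $\min(2,\tau|\omega|)^n\le(2\tau|\omega|)^{n/2}$. Together with \eqref{Evol}, this gives \eqref{EL2}.
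\end{proof}

\section{Cutoff, spectral gap and gradient estimates for the semigroup}\label{S5}

We write $\Lambda=\ln(1/\sigma)$ and $\TV_\sigma(t,z)=\frac12\|P^\sigma_t(z,\cdot)-\mu\|$. This quantity lies in $[0,1]$ and is nonincreasing in $t$. Recall that $M$ is any closed connected manifold of dimension $d\ge2$ with Anosov geodesic flow.

\begin{theorem}\label{T1}
Fix $c_*>0$ and let $\sigma\to0$.
\begin{enumerate}
\item If $c_*<2d/h$, then $\int\TV_\sigma(c_*\Lambda,z)\,d\mu(z)\to1$. If $c_*>\max(2d/h,2/\chi)$, this integral tends to $0$.
\item If $c_*<2d/h_+$, then $\inf_z\TV_\sigma(c_*\Lambda,z)\to1$. If $c_*>\max(2d/h_-,2/\chi_-)$, there is $\kappa>0$ such that $\|P^\sigma_{c_*\Lambda}-\Pi\|_{\sup}\le\sigma^\kappa$ for all small $\sigma$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Ccut}
If $h\le d\chi$, there is a cutoff at time $2dh^{-1}\ln(1/\sigma)$, in $\mu$-probability with respect to the starting point. This applies to every surface with Anosov geodesic flow, and to every manifold with sectional curvatures in $[-b^2,-1]$ where $(d-2)b\le d-1$.

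The cutoff is uniform in the starting point on real hyperbolic manifolds, at time $\frac{2d}{d-1}\ln(1/\sigma)$. It is also uniform on complex hyperbolic manifolds with curvature range $[-4,-1]$, at time $2\ln(1/\sigma)$.
\end{corollary}

\begin{theorem}\label{T2}
There are $\sigma_0,\gamma,K>0$, depending only on $M$, such that for $0<\sigma\le\sigma_0$, $t\ge0$ and $p\in[1,\infty]$,
\begin{equation}\label{Egap}
\|P_t^\sigma-\Pi\|_{L^p\to L^p}\le\|P_t^\sigma-\Pi\|_{\sup}\le2\sigma^{-K}e^{-\gamma t}.
\end{equation}
Hence the spectrum of $L_\sigma$ in $L^2(\mu)$, apart from the simple eigenvalue $0$, lies in $\{{\rm Re}\le-\gamma\}$. Moreover, for $t\ge1$ and $g$ bounded measurable,
\begin{equation}\label{Egrad}
\sigma|\nabla_\cH P^\sigma_tg|+\sigma^2|XP_t^\sigma g|\le C\min\big(1,\sigma^{-K}e^{-\gamma t}\big)\|g\|_\infty .
\end{equation}
\end{theorem}

\begin{theorem}\label{T3}
There are $\sigma_1,\gamma'>0$, depending only on $M$, such that for $0<\sigma\le\sigma_1$ and $t\ge0$,
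\[
\Big|\int f\,(P_t^\sigma-\Pi)g\,d\mu\Big|\le Ce^{-\gamma't}\|f\|_{C^1}\|g\|_{C^1}.
\]
\end{theorem}

In the proofs, constants implicit in $O(\cdot)$ and the small exponent $\kappa>0$ may depend on all the fixed parameters, but not on $\sigma$. The letter $C$ still denotes constants depending only on $M$.

\begin{proof}[Proof of the upper bounds in Theorem \ref{T1}]
We treat the two cases together. A family of kernels $K_\sigma$ is called \emph{negligible} if $\|K_\sigma\|_{\rm av}\to0$ in case 1, and if $\|K_\sigma\|_{\sup}=O(\sigma^\kappa)$ for some $\kappa>0$ in case 2. This property is preserved by multiplication on the right by a kernel with $\|\cdot\|_{\sup}=O(1)$. It is also preserved by multiplication on the left by a signed mixture, of mass $O(1)$, of Markov kernels preserving $\mu$. We must show that $P^\sigma_{c_*\Lambda}-\Pi$ is negligible.

Choose $0<h_1<h$ and $0<\lambda<\lambda'<\chi$ (with $h_-$ and $\chi_-$ in case 2), and $\beta>0$, such that
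\begin{equation}\label{Ebudget}
c_*\ge\max(2d/h_1,\,2/\lambda)+8\beta .
\end{equation}
We fix parameters in the order
\[
1\gg\beta\gg a\gg\ve\gg1/m,
\]
where $m$ is an integer. Each one is small enough in terms of $M,c_*,h_1,\lambda$ and of the preceding ones. We use the blocks \eqref{Eblock} with $T=c_*\Lambda/m$, and Lemma \ref{Lmove} with $S=\lceil1/(a\lambda)\rceil$. Notice that the number $m$ of blocks does not depend on $\sigma$.

\underline{Step 1: decomposition into frequency bands.}
Let $j_*$ be the largest integer with $2a+j_*\ve\le2-\ve$. For $0\le j\le j_*$, put
\[
\tau_j=\sigma^{2a+j\ve},\qquad\mathsf A_j=\frac1{\tau_j}\int_0^{\tau_j}P_s^\sigma\,ds .
\]
Set also $\mathsf A_{-1}=0$ and $\mathsf A_{j_*+1}=I$. For $0\le j\le j_*+1$, let $\mathsf F_j=(I-\mathsf A_{j-1})^n\mathsf A_j$. These operators commute with each other and with the semigroup. Expand
\[
I=\prod_{j=0}^{j_*}\big(\mathsf A_j+(I-\mathsf A_j)\big)^{(n+1)m}.
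\]
In a given monomial, let $j$ be the first index for which $\mathsf A_j$ occurs at least $m$ times, or $j=j_*+1$ if there is none. The monomial is then divisible by $\mathsf F_j^m$. So it suffices to show that $\mathsf F_j^m(P^\sigma_{mT}-\Pi)$ is negligible for each $j$.

Fix $j$. Write $\mathsf F_j=\int P_s^\sigma\,\nu_j(ds)$, where $\nu_j$ has mass at most $2^n$ and support in $[0,d\sigma^{2a}]$. In \eqref{Eblock} we take $F=\int U_s\,\nu_j(ds)$. Thus $F=(I-A_{\tau_{j-1}})^nA_{\tau_j}$, where the first factor is absent if $j=0$ and the second is absent if $j=j_*+1$. We have
\[
\mathsf F_j^mP^\sigma_{mT}=(P^\sigma_{T-1}\mathsf F_jP_1^\sigma)^m,
\]
and by \eqref{Eshift} this differs from $Q_0^m$ by a negligible kernel. It remains to prove that $Q_0^m$ is negligible if $j\ge1$, and that $Q_0^m-\Pi$ is negligible if $j=0$.

\underline{Step 2: amplification of the noise.}
If $j\le j_*$, let $\bar k\ge0$ be the largest integer with $r_{\bar k}^2\le\sigma^\ve\tau_j$. If $j=j_*+1$, let $\bar k=0$. This integer does not depend on $\sigma$. From now on we write $r=r_{\bar k}$. Since $e^{2\lambda T}\le\sigma^{-\ve}$,
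\begin{equation}\label{Er}
r\le\sigma^a,\qquad\tau_{j-1}\le\sigma^{-3\ve}r^2\ \text{ if }j\ge1,\qquad r\ge\sigma^{2a}\ \text{ if }j=0 .
\end{equation}
The sequence $\bk^*$ has a plateau of $m-2\bar k$ entries equal to $\bar k$. By \eqref{Ebudget} and the identity $\Lambda=\ln(r/\sigma)+\ln(1/r)$, its duration is
\begin{equation}\label{Eplateau}
(m-2\bar k)T=c_*\Lambda-\frac2\lambda\ln\frac r\sigma\ \ge\ \frac{2d}{h_1}\ln\frac1r+8\beta\Lambda .
\end{equation}

Write $Q(\bk)=Q_{k_1}\cdots Q_{k_m}$. We claim that
\begin{equation}\label{Eladder}
Q(\bk)-Q_0^m\ \text{ is negligible for every }\bk\in\mathcal K .
\end{equation}
This is trivial if $j=j_*+1$. Otherwise, by Lemma \ref{Lmove}, it is enough to consider a single move inside $\mathcal K$. For $m$ large we have
\[
3T\le\theta a\Lambda,\qquad e^{S\lambda T}\le\sigma^{-a/4},\qquad e^{CT}\le\sigma^{-\ve/2}.
\]
All noise levels are at most $\sigma^a$, so the first two inequalities give the hypotheses of Proposition \ref{Praise}. The last two terms of its bound are at most $\sigma^{\theta a}$ and $\sigma^{\ve/2}$. The first term is at most $Te^{-2(\lambda'-\lambda)T}=O(\sigma^\kappa)$, unless $\ell_T(z)$ or $\ell_T(\ph_{2T}z)$ is smaller than $e^{\lambda'T}$. In case 1, the measure of this exceptional set tends to $0$, and the kernel has bounded mass on it. In case 2, the set is empty for small $\sigma$. This proves \eqref{Eladder}.

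\underline{Step 3: the bands $j\ge1$.}
Let $q=\lfloor\theta a\Lambda/T\rfloor$ and $D=(I-A_{\tau_{j-1}})^n$. In $Q_{\bar k}^q$, expand all averages along the flow except the last factor $D$. This gives a signed mixture, of mass $O(1)$, of kernels $P[\vs]DP_1^r$. The profiles have length in $[qT-1,qT]$, are at most $r$, and equal $r$ on $[0,1]$.

By \eqref{Er} and $\ve\ll a$, Proposition \ref{Posc} applies to each of them. We take $\eta=\sigma^\ve$, $J=e^{h_1qT}$, and the same set
\[
\mathcal G=\{z:\ J_t(z)\ge J\text{ for all }t\in[qT-1,qT]\},
\]
with the same partition, for all profiles. In case 1, $\mu(\mathcal G)\to1$. In case 2, $\mathcal G=SM$ for small $\sigma$. Integrating over the mixture, we obtain a kernel $\hat K$ such that $Q_{\bar k}^q-\hat K$ is negligible and
\[
\|\hat K\|_{\sup}=O(1),\qquad\|\hat K\|_{L^2\to L^2}=O\big(\sigma^{-3n\ve}e^{-h_1qT/2}\big).
\]

Let $N=\lfloor(m-2\bar k-1)/q\rfloor$. Then $N\le2c_*/(\theta a)$, and \eqref{Eplateau} gives
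\[
NqT\ge\frac{2d}{h_1}\ln\frac1r+7\beta\Lambda .
\]
We can write $Q(\bk^*)=K_1Q_{\bar k}(Q_{\bar k}^q)^NK_2$, where $K_1$ and $K_2$ are products of blocks. The kernel
\[
(Q_{\bar k}^q)^N-\hat K^N=\sum_{i=0}^{N-1}Q_{\bar k}^{qi}\,(Q_{\bar k}^q-\hat K)\,\hat K^{N-1-i}
\]
is negligible. By Lemma \ref{Lreg}, $\|Q_{\bar k}\|_{L^2\to L^\infty}\le Cr^{-d}$. Therefore
\[
\|K_1Q_{\bar k}\hat K^NK_2\|_{\sup}
=O\big(r^{-d}\sigma^{-3n\ve N}e^{-h_1NqT/2}\big)
=O\big(\sigma^{7\beta h_1/2-3n\ve N}\big).
\]
Our bound on $N$ does not involve $\ve$, so the exponent is positive for $\ve$ small. With \eqref{Eladder}, this shows that $Q_0^m$ is negligible.

\underline{Step 4: the band $j=0$.}
Now all blocks are Markov kernels preserving $\mu$. We modify $\bk^*$ inside its plateau as follows. After two entries equal to $\bar k$, the sequence descends to $0$ as fast as the constraint $|k_{l+1}-k_l|\le S$ allows. It stays at $0$ for $\lceil\beta\Lambda/T\rceil$ entries, and then climbs back to $\bar k$ in the same way. Since $\bar kT\le\Lambda/\lambda$, each slope, including its top block, lasts at most $(\bar k/S+2)T\le2a\Lambda$. By \eqref{Eplateau} there is room for this modification. We obtain $\bk\in\mathcal K$ with
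\[
Q(\bk)=K_1Q_{\bar k}\,K_\downarrow K_0K_\uparrow\,K_2 .
\]
Here $K_\downarrow$ and $K_\uparrow$ are the two slopes, $K_0$ is the product of the blocks of level $0$ between them, and $K_1,K_2$ are the remaining factors.

The kernel $K_\downarrow$ begins with $P_1^r$, and $K_\uparrow$ ends with $P_1^r$. Lemma \ref{Lreg}, \eqref{Egron} and \eqref{Er} give
\[
\|K_\downarrow^*\|_{L^2\to C^1}+\|K_\uparrow\|_{L^2\to C^1}+\|Q_{\bar k}\|_{L^2\to L^\infty}\le C\sigma^{-Ca}.
\]
The kernel $K_0$ is an average of kernels $P[\vs]$ with $\vs\le\sigma$ and length in $[\beta\Lambda,2\beta\Lambda]$. Test $K_\downarrow K_0K_\uparrow$ against two functions of mean zero, replace each $P[\vs]$ by the flow using \eqref{Egron}, and apply \eqref{Eliv}. This gives
\[
\|K_\downarrow K_0K_\uparrow-\Pi\|_{L^2\to L^2}\le C\sigma^{-Ca}\big(\sigma^{\gamma_0\beta}+\sigma^{1-C\beta}\big).
\]
Thanks to the factor $Q_{\bar k}$, the same bound holds for $\|Q(\bk)-\Pi\|_{\sup}$, with a larger $C$. It is $O(\sigma^\kappa)$ because $1\gg\beta\gg a$. We conclude with \eqref{Eladder}.
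\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{T1}]
Choose $h_1>h$ (in case 2, $h_1>h_+$) and $\ve\in(0,0.01)$ such that $c_*h_1<2d(1-\ve)$. Put $\varrho=\sigma^{1-\ve}$ and $T=c_*\Lambda/m$, where $m$ is a fixed integer such that $(\sigma,T)$ is admissible.

\underline{Step 1.} We claim that for every $z_0$ there is a union of at most $CJ_T(z_0)$ balls of radius $C\varrho$ which contains $Z_T$ with probability $1-o(1)$. This holds uniformly in $z_0$ and in the starting point $Z_0\in B(z_0,2\varrho)$.

Work in the chart $\psi=\psi_{z_0}$, and split $w$, $b_i$ and $V_i$ along $E^+\oplus E^-$. By It\^o's formula, $\zeta_T=w_T^+\,(0,s')\,w_T^-$ with
\[
s'=s_T-\tfrac12\Omega(w_T^+,w_T^-)=\int_0^T\Omega(w_u^-,dw_u^+)-\frac{\sigma^2}2\int_0^T\sum_i\Omega(b_i^+,b_i^-)\,du .
\]
By \eqref{Eb}, $|b_i^+(u)|\le Ce^{-cu}$, and $|D\ph_ub_i^-(v)|\le Ce^{-c(u-v)}$ for $v\le u$. Hence, for all $u$,
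\[
\E|w_u^+|^2+\E|D\ph_uw_u^-|^2\le C\sigma^2 .
\]
By invariance of $\Omega$, we have $\Omega(w_u^-,b_i^+(u))=\Omega(D\ph_uw_u^-,V_i^+)$ and $|\Omega(b_i^+,b_i^-)|\le C$. So $\E|s'|\le C\sigma^2T$. It follows that, with probability $1-o(1)$, the event \eqref{Elin} occurs and the three numbers $|w_T^+|$, $|s'|^{1/2}$, $|D\ph_Tw_T^-|$ are at most $\varrho$.

Write $Z_0=\psi(y)$, with $|y|\le C\varrho$. On the event above, $y\,w_T^+(0,s')$ has gauge at most $C\varrho$. Therefore $y\zeta_T=e^+(0,s'')\,e^-$ with $e^\pm\in E^\pm(z_0)$ and
\[
|e^+|+|s''|^{1/2}+|D\ph_Te^-|\le C\varrho,\qquad|e^-|\le C\sigma^{0.99}.
\]
By \eqref{Elin} and \eqref{Eseg}, $Z_T$ is within distance $C\varrho$ of $\ph_{T+s''}\psi(e^+)$, hence of $\ph_T\psi(e^+)$. The image under $D\ph_T$ of the ball of radius $C\varrho$ in $E^+(z_0)$ is an ellipsoid with semi-axes at least $c\varrho$ and volume at most $C\varrho^nJ_T(z_0)$. It has a $\varrho$-dense subset with at most $CJ_T(z_0)$ points. A last application of \eqref{Eseg} proves the claim.

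\underline{Step 2.} Partition $SM$ into Borel cells, each of which contains a ball of radius $\varrho/2$ and is contained in the concentric ball of radius $\varrho$. A ball of radius $C\varrho$ meets a bounded number of cells. Call a cell \emph{good} if it contains a point where $J_T\le e^{h_1T}$. By Step 1, each good cell has a list of at most $Ce^{h_1T}$ successors. From any point of the cell, the process is in one of these at time $T$ with probability $1-o(1)$.

Let $\mathcal A(z)$ be the union of the cells reached from the cell of $z$ by passing $m$ times from a good cell to one of its successors. Then
\[
\mu(\mathcal A(z))=O\big(e^{h_1mT}\varrho^{2d}\big)=O\big(\sigma^{2d(1-\ve)-c_*h_1}\big)=o(1).
\]
By the Markov property, uniformly in $z$,
\[
\mathbb P_z\big(Z_{mT}\notin\mathcal A(z)\big)\le o(1)+\sum_{l=0}^{m-1}\mathbb P_z\big(J_T(Z_{lT})>e^{h_1T}\big).
\]
In case 1, the $\mu$-integral of the sum is $m\,\mu(J_T>e^{h_1T})$, which tends to $0$. In case 2, the sum vanishes for small $\sigma$.
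\end{proof}

\begin{proof}[Proof of Corollary \ref{Ccut}]
The two thresholds in Theorem \ref{T1}(1) agree when $h\le d\chi$. On a surface, $h=\chi$. If the curvatures lie in $[-b^2,-1]$, the positive Lyapunov exponents lie in $[1,b]$. Then $h\le\chi+(d-2)b\le\chi+d-1\le d\chi$. On a real hyperbolic manifold, $h_\pm=d-1$ and $\chi_-=1$. On a complex hyperbolic manifold, $h_\pm=d$ and $\chi_-=1$. In these two cases we apply Theorem \ref{T1}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $c_*>\max(2d/h_-,2/\chi_-)$, and let $\kappa$ be given by Theorem \ref{T1}(2). Since $(P^\sigma_s-\Pi)(P^\sigma_t-\Pi)=P^\sigma_{s+t}-\Pi$,
\[
\|P^\sigma_t-\Pi\|_{\sup}\le2\sigma^{\kappa\lfloor t/(c_*\Lambda)\rfloor}\le2\sigma^{-\kappa}e^{-\kappa t/c_*}.
\]
The norm on the left bounds the norm of $P_t^\sigma-\Pi$ on $L^\infty$. By the flip symmetry of the adjoint, it also bounds the norm on $L^1$. Interpolation gives \eqref{Egap}, with $K=\kappa$ and $\gamma=\kappa/c_*$. On functions of mean zero, the Laplace transform of the semigroup thus converges in $\{{\rm Re}>-\gamma\}$, which gives the statement on the spectrum. For \eqref{Egrad}, apply Lemma \ref{Lreg} to $(P^\sigma_{t-1}-\Pi)g$.
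\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Assume $\|f\|_{C^1},\|g\|_{C^1}\le1$. For a small fixed $\beta>0$ and $t\le\beta\Lambda$, we have $\sigma e^{Ct}\le e^{-t}$, and the result follows from \eqref{Egron} and \eqref{Eliv}. Put $K'=2K/\gamma$. By \eqref{Egap}, for all $r\le\sigma_0$,
\begin{equation}\label{Elong}
\|P^r_t-\Pi\|_{\sup}\le2e^{-\gamma t/2}\qquad\text{if }t\ge K'\ln(1/r).
\end{equation}
This settles the range $t\ge K'\Lambda$. For $\beta\Lambda\le t\le K'\Lambda$, it is enough to prove a bound $O(\sigma^\kappa)$, uniformly in $t$.

Let $a=\min(\frac12,\beta/(2K'))$ and $\lambda=\chi_-/2$. Let $T=t/m$, where the fixed integer $m$ is so large that $3T\le\theta a\Lambda$, $e^{\lambda T}\le\sigma^{-a/4}$ and $e^{CT}\le\sigma^{-a/2}$. We use the blocks \eqref{Eblock} with $F=A_\tau$ and $\tau=\sigma^a$. Let $\bar k$ be the largest integer with $r_{\bar k}\le\sigma^a$. Then $r_{\bar k}\ge\sigma^{2a}$ and $\bar k\le m/(\lambda\beta)$.

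For $k\le\bar k$, we use \eqref{Eshift} to replace each $A_\tau$ in $Q_k^m$ by the corresponding time average of $P_s^{r_k}$, which commutes with $P^{r_k}_t$. Since $\|P_s^{r_k}g-g\|_\infty\le C(s+r_k)$ for $s\le1$, we obtain
\begin{equation}\label{Eends}
\|Q_k^mg-P_t^{r_k}g\|_\infty=O(\sigma^\kappa).
\end{equation}

For $k<\bar k$, pass from $Q_k^m$ to $Q_{k+1}^m$ by raising one block at a time. Raising an interior block changes the kernel by $O(\sigma^\kappa)$ in $\|\cdot\|_{\sup}$, by Proposition \ref{Praise}. For the first and the last block, \eqref{Egron} gives
\[
\|(Q_{k+1}-Q_k)^*f\|_\infty+\|(Q_{k+1}-Q_k)g\|_\infty\le Ce^{CT}\sigma^a\le C\sigma^{a/2}.
\]
The total number of changes is $O(1)$. With \eqref{Eends}, we find
\[
\int f\,P_t^\sigma g\,d\mu=\int f\,P_t^{r_{\bar k}}g\,d\mu+O(\sigma^\kappa).
\]
Finally $K'\ln(1/r_{\bar k})\le2aK'\Lambda\le t$, so \eqref{Elong} applies to $r_{\bar k}$ and completes the proof.
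\end{proof}

\begin{remark}
The number $2d$ in the cutoff time is the homogeneous dimension of $SM$. In unit time the noise spreads the process over a distance $\sigma$ in the $2d-2$ directions of $\cH$, and over $\sigma^2$ along the flow. The volume occupied then grows like $\sigma^{2d}e^{ht}$. Corollary \ref{Ccut} says that, to first order, equilibrium is reached as soon as this volume permits it.
\end{remark}

\begin{remark}
Two questions are not settled here. When $h>d\chi$, which requires $d\ge3$, Theorem \ref{T1} gives the order of the mixing time but not its constant. In variable curvature, the constant for the worst starting point is in general only located between the two thresholds of Theorem \ref{T1}(2). Theorems \ref{T2} and \ref{T3} are not affected by either restriction.
\end{remark}

\end{document}
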